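\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Spec}{\operatorname{Spec}}
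\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dlog}{d\log}
\newcommand{\DF}{\operatorname{DF}}

\begin{document}
\title{Integral de Rham cohomology of semistable models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the logarithmic de Rham cohomology of a proper semistable formal
scheme over a complete discrete valuation ring, with its torsion, its Hodge
filtration and its cup product, is a functor of the rigid generic fiber. In
particular, two semistable models of the same variety have canonically
isomorphic integral de Rham and Hodge cohomology, and their special fibers have
the same logarithmic Hodge numbers. This removes the torsion-freeness
hypothesis from the model independence theorem of \v{C}esnavi\v{c}ius and
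Koshikawa.

The proof attaches an integral cycle class to each smooth subvariety of the
generic fiber, and shows that these classes multiply as they do on the generic
fiber, however badly the closures meet. It needs neither resolution of
singularities nor $p$-adic Hodge theory, and it is valid in every
characteristic.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
Let $\sO$ be a complete discrete valuation ring with fraction field $K$ and
residue field $k$, and let $X$ be a smooth proper variety over $K$, algebraic
or rigid analytic. A semistable model $\sX$ of $X$ gives an integral structure
on the de Rham cohomology of $X$, namely the cohomology
$H^i_{\log\mathrm{dR}}(\sX/\sO)$ of the complex of relative logarithmic forms.
It is natural to ask whether this $\sO$-module depends on the model. The usual
way to answer such a question is to join two models by a chain of blow-ups with
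good centers. If $k$ has characteristic $p>0$, no such chain is known to exist
in higher dimension.

For curves, the question was treated by Cais \cite{Cais}. In arbitrary
dimension, progress has come from integral $p$-adic Hodge theory. Bhatt, Morrow
and Scholze \cite{BMS} recover the crystalline cohomology of a smooth model from
the generic fiber, if it is torsion-free in two consecutive degrees.
\v{C}esnavi\v{c}ius and Koshikawa \cite[\S 8]{CK} show, in mixed characteristic
and for perfect $k$, that if $H^i_{\log\mathrm{dR}}(\sX/\sO)$ and
$H^{i+1}_{\log\mathrm{dR}}(\sX/\sO)$ are both free, then the first of these is
determined by the $p$-adic \'etale cohomology of $X$. Thus any two semistable
models that satisfy this hypothesis give the same lattice. The torsion is out of
reach of this method: the examples of \cite[\S 2]{BMS} have torsion in de Rham
cohomology that \'etale cohomology does not see.

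Here we prove model independence with no hypothesis on the cohomology. Our main
result is theorem~\ref{thm:Main}. For proper semistable formal schemes $\sX$ and
$\sY$, it attaches to every morphism $f:X\to Y$ of their generic fibers a map
\[
f^\sharp:R\Gamma_{\log\mathrm{dR}}(\sY/\sO)\to R\Gamma_{\log\mathrm{dR}}(\sX/\sO)
\]
in the filtered derived category of $\sO$-modules. These maps are compatible
with composition and cup product. They agree with the usual pull-back after
tensoring with $K$, and also integrally whenever $f$ extends to the models.
Hence the integral Hodge and de Rham cohomology, the spectral sequence that
relates them, and the logarithmic Hodge numbers of the special fiber are all
invariants of $X$. We also find that the Galois group acts on these groups for a
potentially semistable variety, whether or not it acts on a semistable model,
and that a generically \'etale map of degree invertible in $\sO$ induces a split
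injection.

The map $f^\sharp$ is the action of the closure of the graph of $f$. The
construction of a cycle class by coherent duality goes back to Ang\'eniol and
El Zein \cite{AE}. The use of correspondences on Hodge cohomology as a
substitute for resolution of singularities is due to Chatzistamatiou and
R\"ulling \cite{CR}; Godfrey \cite{Godfrey} has a logarithmic version over a
field. For smooth projective models and perfect $k$, the results of \cite{CR}
and the specialization of Chow groups \cite[\S 20.3]{Fulton} already show that
the special fibers have the same Hodge numbers. The analogous problem of
independence of the compactification, for logarithmic crystalline cohomology
over a field, was solved by Annala, Hoyois and Iwasa \cite{AHI} using motivic
spectra.

The difficulty in our situation is the composition law. Two subvarieties that
are transverse in the generic fiber may have closures that meet along large
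subsets of the special fiber. These could contribute torsion classes, which are
invisible over $K$. We show that they contribute nothing. For a divisor, this
comes from the fact that a form $\dlog f_1\wedge\ldots\wedge\dlog f_d$ is a
regular differential along the special fiber of \emph{any} model. Two kinds of
blow-up reduce the general case to this one.

We expect the same functoriality for logarithmic crystalline and
$A_{\mathrm{inf}}$-cohomology, but we do not prove it here.

In section~\ref{sec:Models} we describe the models and modifications that we
use. Section~\ref{sec:Forms} treats logarithmic forms, regular differentials and
cohomology with supports. In section~\ref{sec:Classes} we construct the cycle
classes and prove their compatibility with pull-back and products. The main
theorem and its consequences are in section~\ref{sec:Action}.

\section{Toroidal models}\label{sec:Models}

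\subsection{Charts}
Fix a uniformizer $\pi$ of $\sO$. A \emph{model} is a separated, quasi-compact,
flat formal $\sO$-scheme, topologically of finite type, whose rigid generic
fiber is smooth and equi-dimensional. We write $X,W,\ldots$ for the generic
fibers of $\sX,\sW,\ldots$, and the dimension of a model is that of its generic
fiber. All differentials are continuous and relative to $\sO$. An
\emph{extension of scalars} is a base change to the ring of integers $\sO'$ of a
finite extension of $K$. Since $\sO'$ is finite and free over $\sO$, identities
between cohomology classes, or between morphisms in a derived category, can be
checked after an extension of scalars.

We identify a monomial $\pi^at^u\in K[t_1^{\pm1},\ldots,t_n^{\pm1}]$ with the
affine function $a+\langle u,-\rangle$ on $\R^n$. Let $Q\subset\R^n$ be a
polytope, of any dimension, with vertices in $\Z^n$. Let $A_Q$ be the $\sO$-span
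of the monomials that are non-negative on $Q$, and let $\sU_Q$ be the $\pi$-adic
completion of $\Spec A_Q$. These are the toric schemes of
\cite[IV, \S 3]{KKMS}. They are normal and Cohen--Macaulay. The vertices of $Q$
give open subsets isomorphic to $\widehat\G_m^n$, whose union is dense. We have
$\sU_Q\times\sU_R=\sU_{Q\times R}$, and an extension of scalars of ramification
index $e$ replaces $Q$ by $eQ$.

\begin{defn}
A \emph{chart} of a model $\sW$ is an affine formal scheme $\Spf A$, \'etale
over $\sW$, that admits an \'etale map to some $\sU_Q$. The model is
\emph{toroidal} if it is covered by charts. It is \emph{semistable} if it is
covered by charts that are \'etale over
\begin{equation}\label{eqn:SS}
\Spf\sO\langle t_0,\ldots,t_m,t_{m+1}^{\pm1},\ldots,t_n^{\pm1}\rangle/
(t_0\cdots t_m-\pi^q),
\end{equation}
where $m\ge0$ and $q\ge1$ may depend on the chart.
\end{defn}

In \eqref{eqn:SS} the polytope is the simplex with vertices
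$0,qe_1,\ldots,qe_m$, and $t_0,\ldots,t_m$ are $q$ times its barycentric
coordinates. A product of toroidal models is toroidal. Both classes are stable
under extension of scalars.

We will use the standard fact that, \'etale locally on a toroidal model, a
function that is invertible on the generic fiber is the product of a monomial
and a unit \cite[11.6]{Kato}.

\subsection{Modifications}

\begin{defn} Let $\sW$ be a toroidal model.

(1) A morphism $\rho:\sW'\to\sW$ is a \emph{toric modification} if, over the
charts of some covering, it is pulled back from the morphism to $\sU_Q$ given by
a subdivision of $Q$ into lattice polytopes.

(2) A closed immersion $i:\sV\to\sW$ is \emph{strict}, of codimension $c$, if
each point of $\sV$ has an \'etale neighborhood in $\sW$ with an \'etale map to
some $\sU_Q\times\widehat\A^c$, under which $\sV$ is the inverse image of
$\sU_Q\times0$.
\end{defn}

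A toric modification is proper and is an isomorphism on generic fibers, and its
source is toroidal. It satisfies $R\rho_*\sO_{\sW'}=\sO_\sW$
\cite[11.3]{Kato}.

For a strict immersion of codimension $c\ge1$, let $b:\widetilde\sW\to\sW$ be
the blow-up along $\sV$, with exceptional divisor $\sE$. The local description
shows that $\sV$, $\widetilde\sW$ and $\sE$ are toroidal, that
$\sE\to\widetilde\sW$ is strict of codimension one, and that $\sE\to\sV$ is
smooth.

\subsection{Graphs}
The graph of a morphism of semistable models need not be a regular immersion.
The next lemma is a form of the usual exactification of the diagonal in
logarithmic geometry.

\begin{lem}\label{lem:Graph}
Let $h:\sV\to\sW$ be a morphism, with $\sV$ toroidal and $\sW$ a finite product
of semistable models. After an extension of scalars, there are toric
modifications $\sigma:\sV'\to\sV$ and $\rho:\sB\to\sV\times\sW$, and a strict
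immersion $i:\sV'\to\sB$, such that $\rho\circ i=(\id,h)\circ\sigma$.
\end{lem}

\begin{proof}
Write $\sW=\prod_\nu\sY_\nu$. Cover each factor by finitely many charts
\eqref{eqn:SS}, and let $N$ be a common multiple of the integers $q$ that occur.
On such a chart of $\sY_\nu$, put $s_{\nu j}=t_j^{N/q}$ for $0\le j\le m$. At a
geometric point, the $s_{\nu j}$ that are not units are equations for $N$ times
the branches of the special fiber. Thus the ideals
\[
\sJ=\prod_\nu\prod_{j,l}\,(p_1^*h^*s_{\nu j},\ p_2^*s_{\nu l}),
\]
formed near $(v,w)$ with any charts around $h(v)$ and around $w$, glue to a
coherent open ideal on $\sV\times\sW$.

Let $\sB$ be the normalized blow-up of $\sJ$, and let $\sV'$ be the normalized
blow-up of $(\id,h)^{-1}\sJ\cdot\sO_\sV$. Normalization is finite and commutes
with \'etale localization, since our rings are excellent; see
\cite[\S 1.2]{ConradIrr}. Both ideals are locally generated by monomials, so
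both blow-ups are locally given by subdivisions into rational polytopes.
Finitely many charts suffice. If we first make a sufficiently ramified extension
of scalars, then all the vertices become integral, and we have toric
modifications. The graph lifts to a proper morphism $i:\sV'\to\sB$.

It remains to describe $i$ locally. Choose charts $U\to\sU_Q$ around $v$ and
$U_1\to\sU_R$ around $h(v)$, with $R\subset\R^n$ a product of simplices. We
arrange that $v$ maps to the closed orbit, that $h$ lifts to $U\to U_1$, and
that each $h^*t_a$ is a unit times a monomial $m_a$. The $m_a$ define an
integral affine map $\phi:Q\to R$. The inverse image of the graph of $h$ in
$U\times U_1$ contains the graph of the lift as an open and closed subset; we
remove the other components.

The subdivision of $Q\times R$ is cut out by the equations
$\lambda_{\nu j}(\phi(x))=\lambda_{\nu l}(y)$, where the $\lambda_{\nu j}$ are
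the barycentric coordinates. The equations with $j=l$ define the graph of
$\phi$. This graph is therefore a subcomplex, and its cells are the graphs over
the cells $Q'$ of the subdivision of $Q$. For such a cell, the functions
$t_a/m_a$ identify the associated toric formal scheme with
$\sU_{Q'}\times\widehat\G_m^n$. So the corresponding piece of $\sB$ is smooth
and separated over the piece $U\times_{\sU_Q}\sU_{Q'}$ of $\sV'$, and $i$ is a
section of this smooth morphism. Thus $i$ is an immersion with the required
local form. It is closed because it is proper.
\end{proof}

\section{Differential forms}\label{sec:Forms}

\subsection{Logarithmic forms}

\begin{defn}
For a toroidal model $\sW$, let $\Omega^p_\sW$ be the \'etale sheaf of $p$-forms
on the generic fiber that extend over the smooth locus of $\sW$. We write
$\Omega^p_A$ for its sections over a chart $\Spf A$.
\end{defn}

Since $A$ is normal and the smooth locus is dense in the special fiber,
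$\Omega^1_A$ is free on $\dlog t_1,\ldots,\dlog t_n$, and
$\Omega^p_A=\bigwedge^p\Omega^1_A$. Thus $\Omega^\bullet_\sW$ is the usual
relative \emph{logarithmic} de Rham complex. Its formation is compatible with
products and with extension of scalars. It is functorial for all morphisms $h$
of toroidal models, because $h^*t_a$ is locally a monomial times a unit.

\begin{lem}\label{lem:Descent}
Let $\sW$ be toroidal.

(1) If $\rho:\sW'\to\sW$ is a toric modification, then
$\Omega^p_\sW\to R\rho_*\Omega^p_{\sW'}$ is an isomorphism.

(2) If $\sV\to\sW$ is a strict immersion with blow-up $b$, then the pull-back
maps give a distinguished triangle on $\sW$
\[
\Omega^p_\sW\to Rb_*\Omega^p_{\widetilde\sW}\oplus\Omega^p_\sV\to
Rb_*\Omega^p_\sE\to\Omega^p_\sW[1].
\]
\end{lem}

\begin{proof}
For (1), we have $\rho^*\Omega^p_\sW=\Omega^p_{\sW'}$, and we apply the
projection formula.

For (2), flat base change and the product decomposition of forms reduce us to
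the blow-up of the origin in $\A^c_\Z$. This case is well known \cite{Gros,GNA},
and we recall the computation. Push the sheaf of $p$-forms on the blow-up down
to $\P^{c-1}$, and grade it by homotheties. In degree $0$ we get
$\Omega^p_{\P^{c-1}}$. In degree $m>0$ we get
$\bigwedge^p\Z^c\otimes\sO_{\P^{c-1}}(m-p)$. For $p\le c$ we have $m-p>-c$, so
this sheaf has no higher cohomology, and its sections are the $p$-forms of
degree $m$ on $\A^c$.
\end{proof}

\subsection{Regular differentials}
We recall the dualizing module in the concrete form given by the theory of
regular differential forms \cite{KW}. Let $\Spf B$ be an affine model of
dimension $d$, not necessarily normal. Choose a surjection from
$R=\sO\langle x_1,\ldots,x_N\rangle$ to $B$, and set
\[
\omega_B=\Ext_R^{N-d}(B,\ R\cdot dx_1\wedge\ldots\wedge dx_N).
\]
If $\underline{f}$ is a regular sequence of length $N-d$ in the kernel, then
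$\omega_B\cong\Hom_R(B,R/(\underline{f}))$. Hence $\omega_B$ is
$\pi$-torsion-free and satisfies Serre's condition $S_2$. The Koszul isomorphism
for the regular immersion defined by $R_K\to B_K$ identifies $\omega_B[1/\pi]$
with $\Omega^d_{B_K}$. We regard $\omega_B$ as a submodule of $\Omega^d_{B_K}$.
By $S_2$, a form on $B_K$ lies in $\omega_B$ if it does so at each height one
prime containing $\pi$.

\begin{lem}\label{lem:Omega}
(1) The submodule $\omega_B$ does not depend on the presentation, and commutes
with extension of scalars. At the smooth points of $\Spf B$ it is the module of
ordinary $d$-forms.

(2) If $B\subset B_1\subset B_K$ with $B_1$ finite over $B$, then
$\omega_{B_1}\subset\omega_B$.

(3) Let $\Spf A$ be a chart of dimension $n=d+r$, and let $A\to B$ be
surjective. Then the Koszul isomorphism on the generic fiber identifies
$\Ext^r_A(B,\Omega^n_A)$ with $\omega_B$.
\end{lem}

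\begin{proof}
These are standard compatibilities of duality for finite morphisms
\cite[\S\S 2.5--2.8]{Conrad}. For (2) we may assume that $B_1=B[u]$. Choose a
monic polynomial $g$ over $R$ that kills $u$. The residue
$a\mapsto\operatorname{Res}(a\,du/g)$ gives an isomorphism
\[
\Ext^{j+1}_{R\langle u\rangle}(B_1,R\langle u\rangle\,du)\cong\Ext^j_R(B_1,R),
\]
and the right-hand side maps to $\Ext^j_R(B,R)$. After inverting $\pi$, the
element $u$ is the image of some $a\in R_K$, and the composite is the Koszul
isomorphism for $u-a$, up to sign. This proves (2). The case $B_1=B$ gives the
independence of the presentation, and the rest of (1) is clear.

For (3), the modules $\omega_A$ and $\Omega^n_A$ are both $S_2$. They agree on
the generic fiber and at the generic points of the special fiber, so they are
equal. Present $B$ through a surjection $R\to A$. As $A$ is Cohen--Macaulay,
$R\Hom_R(A,R)$ is $\omega_A$ placed in degree $N-n$. Thus
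$\Ext^r_A(B,\omega_A)=\omega_B$, and we conclude by the transitivity of the
Koszul isomorphisms.
\end{proof}

The following lemma is used twice: to construct the cycle classes, and to show
that components in the special fiber do not contribute to their restrictions.

\begin{lem}\label{lem:Key}
Let $\Spf B$ be an affine model of dimension $d$, and let $\fq\subset B$ be a
height one prime containing $\pi$. For any non-zero-divisors $f_1,\ldots,f_d$ in
$B_K$, we have
\[
\dlog f_1\wedge\ldots\wedge\dlog f_d\in(\omega_B)_\fq.
\]
\end{lem}

\begin{proof}
Call this form $\eta$. We use the reduced fiber theorem
\cite[theorem 1.3]{BLR}. Since $B_K$ is geometrically reduced, there is an
extension of scalars $\sO'$ such that the integral closure $B_1$ of
$B\otimes\sO'$ in its generic fiber is finite over $B\otimes\sO'$ and has
geometrically reduced special fiber. At a prime of $B_1$ over $\fq$, the model
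$\Spf B_1$ is therefore smooth, and the local ring of $B_1$ is a discrete
valuation ring whose uniformizer can be taken in $\sO'$. In this ring each $f_j$
is a constant times a unit, so $\eta$ is an ordinary $d$-form there. By
lemma~\ref{lem:Omega},
\[
\eta\in(\omega_{B_1})_\fq\subset(\omega_B)_\fq\otimes_\sO\sO'.
\]
Since $\sO$ is a direct summand of $\sO'$, it follows that
$\eta\in(\omega_B)_\fq$.
\end{proof}

\subsection{Cohomology with supports}
Let $\DF(\sO)$ be the derived category of complexes of $\sO$-modules with a
finite decreasing filtration. Its unit $\mathbf 1$ is $\sO$, with $F^0=\sO$ and
$F^1=0$. Define $C\langle r\rangle$ by $F^j(C\langle r\rangle)=F^{j+r}C[2r]$.
For a toroidal model we set
\[
C(\sW)=R\Gamma(\sW,\Omega^\bullet_\sW),\qquad
F^rC(\sW)=R\Gamma(\sW,\Omega^{\ge r}_\sW).
\]
This is a commutative algebra in $\DF(\sO)$.

Let $\sZ\subset\sW$ be a closed formal subscheme, with ideal $I$ on a chart
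$\Spf A$. The differential extends to the localizations of $A$, so
$\Omega_A^\bullet$ is a filtered complex of sheaves on the \emph{scheme}
$\Spec A$. We define
\[
C_\sZ(\sW)=\operatorname*{holim}_{\Spf A}\,
R\Gamma_{V(I)}(\Spec A,\Omega^\bullet_A),\qquad
H^{2r,r}_\sZ(\sW)=H^{2r}(F^rC_\sZ(\sW)).
\]
The graded pieces of the terms of this limit are the complexes
$R\Gamma_I(\Omega^p_A)[-p]$. These are computed by the finite complex of
localizations attached to a set of generators of $I$. They therefore satisfy
\'etale descent, as the $\Omega^p_A$ do. We have pull-back maps, cup products
and maps that enlarge the support, and $C_\sW(\sW)=C(\sW)$.

The functor $R\Gamma_I$ commutes with the \v{C}ech complex of a finite affine
cover. Consequently, both parts of lemma~\ref{lem:Descent} hold for the
complexes $F^rC_\sZ$, with supports in the inverse images of $\sZ$.

\begin{lem}\label{lem:Purity}
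Suppose that on each chart all minimal primes of $I$ have height $r$. Then
$H^{2r,r}_\sZ(\sW)$ is the group of compatible families of $d$-closed elements
of the modules $H^r_I(\Omega^r_A)$. For each $p$, the module $H^r_I(\Omega^p_A)$
injects into the sum of its localizations at the minimal primes of $I$.
\end{lem}

\begin{proof}
The module $\Omega^p_A$ is free and $A$ is Cohen--Macaulay. So
$H^j_J(\Omega^p_A)=0$ whenever $j$ is smaller than the height of the ideal $J$.
Taking $J=I$, we see that $R\Gamma_{V(I)}(\Omega_A^{\ge r})$ has no cohomology
below degree $2r$, and that in degree $2r$ its cohomology is the kernel of $d$
on $H^r_I(\Omega^r_A)$. Taking $J\supset I$ of height greater than $r$, we see
that $H^0_J(H^r_I(\Omega^p_A))=H^r_J(\Omega^p_A)=0$.
\end{proof}

\section{Cycle classes}\label{sec:Classes}
In this section, $\sW$ is a toroidal model of dimension $n$, and $Z\subset W$ is
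a smooth closed rigid subvariety of pure codimension $r$. We put $d=n-r$. Let
$\sZ\subset\sW$ be the closure of $Z$, that is, the $\sO$-flat closed formal
subscheme with generic fiber $Z$. On a chart $\Spf A$ we write $I$ for its
ideal, and we set $B=A/I$. The minimal primes of $I$ have height $r$ and do not
contain $\pi$. By lemma~\ref{lem:Purity}, the modules $H^r_I(\Omega^p_A)$ are
$\pi$-torsion-free.

\subsection{The class of a subvariety}
Locally on $\Spec A_K$, the ideal $I$ is generated by a regular sequence
$f_1,\ldots,f_r$. The symbols
\[
\left[\begin{matrix}df_1\wedge\ldots\wedge df_r\\ f_1,\ldots,f_r\end{matrix}\right]
\]
glue to the usual fundamental class $c_Z\in H^r_I(\Omega^r_A)[1/\pi]$. We fix
signs so that this symbol is the cup product of the classes of the divisors
$f_j=0$. The class $c_Z$ is closed, and is compatible with transverse pull-back
and with external products.

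\begin{prop}\label{prop:Class}
There is a unique class $[Z]\in H^{2r,r}_\sZ(\sW)$ that restricts to $c_Z$ on
the generic fiber of every chart.
\end{prop}

\begin{proof}
The pairing $\Omega^{r+j}_A\otimes\Omega^{d-j}_A\to\Omega^n_A$ is perfect. With
lemma~\ref{lem:Omega}(3), this gives
\begin{equation}\label{eqn:Dual}
\Hom_A(\Omega_A^{d-j},\omega_B)=\Ext^r_A(B,\Omega_A^{r+j})\subset
H^r_I(\Omega_A^{r+j}).
\end{equation}
For $j=0$, after inverting $\pi$, the class $c_Z$ corresponds up to sign to the
restriction of $d$-forms to $Z$. The module $\Omega^d_A$ has a basis of forms
$\dlog t_{a_1}\wedge\ldots\wedge\dlog t_{a_d}$, with the $t_a$ invertible in
$A_K$. By lemma~\ref{lem:Key}, their restrictions lie in $\omega_B$. Hence
$c_Z\in H^r_I(\Omega^r_A)$.

As there is no $\pi$-torsion, these elements are closed and are compatible with
change of chart. Now apply lemma~\ref{lem:Purity}.
\end{proof}

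We also write $[Z]$ for the image of this class with any larger support. By
uniqueness, $[Z]$ commutes with extension of scalars and is additive for
disjoint unions.

\begin{defn}
A morphism $h:\sV\to\sW$ of toroidal models \emph{respects} $Z$ if its generic
fiber is transverse to $Z$, and $h^*[Z]=[h^{-1}Z]$ in
$H^{2r,r}_{h^{-1}\sZ}(\sV)$.
\end{defn}

Note that $h^{-1}\sZ$ may have components of codimension less than $r$ in the
special fiber. In general this equality cannot be checked on the generic fiber.

\subsection{Flat maps and modifications}

\begin{lem}\label{lem:Flat}
A flat morphism whose generic fiber is transverse to $Z$ respects $Z$. If $\sW'$
is a second toroidal model and $Z'\subset W'$ is smooth, then
$[Z\times Z']=p_1^*[Z]\cup p_2^*[Z']$.
\end{lem}

\begin{proof}
The formal schemes $h^{-1}\sZ$ and $\sZ\times\sZ'$ are flat over $\sO$, so they
are the closures of their generic fibers. Both identities follow from the
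uniqueness in proposition~\ref{prop:Class}.
\end{proof}

\begin{lem}\label{lem:Recognize}
Let $h:\sW'\to\sW$ be a morphism of toroidal models. Suppose that $W'\to W$ is
transverse to $Z$, and is an isomorphism over a Zariski open subset whose
intersection with $Z$ is dense in $Z$. If $c\in H^{2r,r}_\sZ(\sW)$ satisfies
$h^*c=[h^{-1}Z]$ in $H^{2r,r}_{h^{-1}\sZ}(\sW')$, then $c=[Z]$.
\end{lem}

\begin{proof}
Let $\fp$ be a minimal prime of $I$ on a chart $\Spf A$. Choose a maximal ideal
of $A_K$ that contains $\fp$ and lies over the given open subset. It lifts to a
maximal ideal of $A'_K$, for some chart $\Spf A'$ of $\sW'$ over $\Spf A$. The
map between the two local rings is faithfully flat, since it induces an
isomorphism of completions. The element $c-c_Z$ of $H^r_I(\Omega^r_A)$ vanishes
over $A'_K$. It therefore vanishes at the chosen maximal ideal,and hence at $\fp$. Apply lemma~\ref{lem:Purity}.
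\end{proof}

\begin{cor}\label{cor:Toric}
A toric modification $\rho:\sW'\to\sW$ respects $Z$.
\end{cor}

\begin{proof}
By lemma~\ref{lem:Descent}(1) with supports, the class of $Z$ in
$H^{2r,r}_{\rho^{-1}\sZ}(\sW')$ is $\rho^*c$ for some $c\in H^{2r,r}_\sZ(\sW)$.
Lemma~\ref{lem:Recognize} gives $c=[Z]$.
\end{proof}

\subsection{Strict immersions}

\begin{prop}\label{prop:Strict}
A strict immersion $i:\sV\to\sW$ with $V$ transverse to $Z$ respects $Z$.
\end{prop}

\begin{proof}
In codimension zero this is lemma~\ref{lem:Flat}.

\medskip\noindent
{\bf Step 1: Codimension one.} We work on a chart $\Spf A$ on which $\sV$ is
defined by $t=0$, and $dt$ is part of a basis of $\Omega^1_A$. Put $\bar A=A/t$.
By transversality, $t$ is a non-zero-divisor in $B$. Thus all minimal primes of
$I\bar A$ have height $r$. By lemma~\ref{lem:Purity}, it suffices to compare
$i^*[Z]$ and $[Z\cap V]$ at such a prime $\fq$.

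If $\pi\notin\fq$, the two classes are given by the same symbol. Suppose that
$\pi\in\fq$. Then $\fq$ does not lie on the closure of $Z\cap V$, so we must
show that $i^*[Z]$ vanishes at $\fq$.

Under \eqref{eqn:Dual} with $j=1$, the class $dt\wedge c_Z$ corresponds up to
sign to the map
\[
\Omega_A^{d-1}\to\omega_B,\qquad \eta\mapsto t\cdot(\dlog t\wedge\eta)|_Z.
\]
The prime $\fq$ has height one in $B$. By lemma~\ref{lem:Key}, applied with
$f_1=t$, this map takes its values in $t\cdot(\omega_B)_\fq$. Hence
\[
dt\wedge c_Z\in t\cdot H^r_I(\Omega^{r+1}_A)_\fq .
\]
(If $d=0$, this holds because $\Omega_A^{r+1}=0$.) So $dt\wedge c_Z$ has image
zero in $H^r_I(\Omega^{r+1}_A/t)_\fq$. This image is also the image of $i^*[Z]$
under the map
\[
dt\wedge(-):\Omega^r_{\bar A}\to\Omega^{r+1}_A/t,
\]
which is a split injection of $\bar A$-modules. Therefore $i^*[Z]$ vanishes at
$\fq$.

\medskip\noindent
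{\bf Step 2: Arbitrary codimension.} Let $b:\widetilde\sW\to\sW$ be the blow-up
along $\sV$, and let $e:\sE\to\sV$ be the exceptional divisor. Since $V$ is
transverse to $Z$, so is $b$, and $\widetilde Z=b^{-1}Z$ is smooth and
transverse to $E$. Lemma~\ref{lem:Descent}(2), with supports, gives an exact
sequence
\[
H^{2r,r}_\sZ(\sW)\to
H^{2r,r}_{b^{-1}\sZ}(\widetilde\sW)\oplus H^{2r,r}_{\sZ\cap\sV}(\sV)\to
H^{2r,r}_{e^{-1}(\sZ\cap\sV)}(\sE).
\]
The classes $[\widetilde Z]$ and $[Z\cap V]$ both pull back to
$[e^{-1}(Z\cap V)]$ on $\sE$, the first by Step 1 and the second by
lemma~\ref{lem:Flat}. So there is a $c\in H^{2r,r}_\sZ(\sW)$ with
$b^*c=[\widetilde Z]$ and $i^*c=[Z\cap V]$. By lemma~\ref{lem:Recognize}, the
first equation implies that $c=[Z]$. The second is then our assertion.
\end{proof}

\subsection{Pull-back and products}
From now on we forget the supports. We view $[Z]$ as an element of
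$H^{2r}(F^rC(\sW))$, or equivalently as a morphism
$\mathbf 1\to C(\sW)\langle r\rangle$.

\begin{thm}\label{thm:Product}
Let $\sW$ be a finite product of semistable models, and let $Z,Z'\subset W$ be
smooth closed subvarieties of pure codimension.

(1) Let $\sV$ be toroidal, and let $h:\sV\to\sW$ be a morphism whose generic
fiber is transverse to $Z$. Then $h^*[Z]=[h^{-1}Z]$.

(2) If $Z$ and $Z'$ are transverse in $W$, then $[Z]\cup[Z']=[Z\cap Z']$.
\end{thm}

\begin{proof}
For (1) we may extend scalars and apply lemma~\ref{lem:Graph}. This gives
$h\circ\sigma=p_2\circ\rho\circ i$. We pull $[Z]$ back along $p_2$, $\rho$ and
$i$ in turn. By lemma~\ref{lem:Flat}, corollary~\ref{cor:Toric} and
proposition~\ref{prop:Strict}, the result is the class of $h^{-1}Z$ on $\sV'$.
By corollary~\ref{cor:Toric} again,
\[
\sigma^*h^*[Z]=\sigma^*[h^{-1}Z].
\]
The map $\sigma^*$ is an isomorphism by lemma~\ref{lem:Descent}(1).

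For (2), apply (1) to the diagonal $\sW\to\sW\times\sW$ and to $Z\times Z'$, and
use lemma~\ref{lem:Flat}.
\end{proof}

\begin{lem}\label{lem:Gysin}
Let $\sW$ be toroidal and let $i:\sZ\to\sW$ be a strict immersion of codimension
$r$. Then the morphism
\[
[Z]\cup(-):C(\sW)\to C(\sW)\langle r\rangle
\]
factors through $i^*:C(\sW)\to C(\sZ)$. For an arbitrary smooth $Z$, the same
morphism, tensored with $K$, factors through the restriction to
$R\Gamma(Z,\Omega^\bullet_Z)$.
\end{lem}

\begin{proof}
The ideal $I$ is locally generated by a regular sequence of length $r$, so
$R\Gamma_I(\Omega^p_A)$ is concentrated in degree $r$. Thus $C_\sZ(\sW)[r]$ is
the hypercohomology of the complex of local cohomology sheaves
$\sH^r_I(\Omega^\bullet_\sW)$, filtered by the degree of forms. The product with
$[Z]$ is induced by the map of complexes
\[
\Omega^\bullet_\sW\to\sH^r_I(\Omega_\sW^{\bullet+r}),\qquad
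\eta\mapsto c_Z\wedge\eta.
\]
The symbol $c_Z$ is killed by the $f_j$ and by the $df_j$. Hence this map
factors through $\Omega^\bullet_\sW/(I,dI)=\Omega^\bullet_\sZ$. After inverting
$\pi$, the argument applies to any smooth $Z$.
\end{proof}

\section{The action of correspondences}\label{sec:Action}

\subsection{The trace}
For a proper toroidal model $\sY$, the complexes $F^jC(\sY)$ are perfect. If
$\sX$ is a second proper toroidal model, then the K\"unneth formula for coherent
sheaves gives
\[
C(\sX\times\sY)\cong C(\sX)\otimes^L_\sO C(\sY).
\]

\begin{lem}\label{lem:Trace}
Let $\sY$ be a proper toroidal model of dimension $n$. There is a morphism
$\tr:C(\sY)\langle n\rangle\to\mathbf 1$, compatible with extension of scalars,
such that $\tr[y]=1$ for each $y\in Y(K)$ that specializes to a smooth point of
$\sY$.
\end{lem}

\begin{proof}
The reduction $\sY_m$ of $\sY$ modulo $\pi^m$ is proper and Cohen--Macaulay over
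$\sO/\pi^m$. Its relative dualizing sheaf is $\Omega^n_\sY/\pi^m$, by
lemma~\ref{lem:Omega}. The trace maps of Grothendieck duality commute with base
change \cite[theorem 3.6.5]{Conrad}, so they give a map
$\tr:H^n(\sY,\Omega^n_\sY)\to\sO$. On the local cohomology at a smooth rational
point, this map is the residue in local coordinates. With the right choice of
sign we thus have $\tr[y]=1$.

We claim that $\tr$ vanishes on the image of $H^n(\sY,\Omega_\sY^{n-1})$ under
$d$. After an extension of scalars, choose a smooth rational point $y_j$ on each
irreducible component of the special fiber. The complement of these points has
no proper component, so its coherent cohomology vanishes in degree $n$
\cite{Kleiman}. Hence $H^n(\sY_m,\Omega^{n-1}_\sY/\pi^m)$ is generated by the
local cohomology groups at the $y_j$. The residue of an exact form is zero, and
this proves the claim.

So $\tr$ factors through $H^{2n}(C(\sY))$. The complex $C(\sY)$ has no
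cohomology above degree $2n$, and $F^{n+1}C(\sY)=0$. We therefore obtain a
morphism in $\DF(\sO)$.
\end{proof}

We write $\int_\sY$ for the morphism
$\id\otimes\tr:C(\sX\times\sY)\langle n\rangle\to C(\sX)$. It is
$C(\sX)$-linear, and it commutes with pull-back in the variable $\sX$.

\subsection{Functoriality}

\begin{defn}
Let $\sX$ and $\sY$ be proper semistable models, with $\dim Y=n$, and let
$f:X\to Y$ be a morphism of rigid varieties. Let
$\gamma_f\in H^{2n}(F^nC(\sX\times\sY))$ be the class of the graph of $f$.
Define $f^\sharp$ to be the composition
\[
C(\sY)\xrightarrow{\ p_2^*\ }C(\sX\times\sY)\xrightarrow{\ \gamma_f\cup(-)\ }
C(\sX\times\sY)\langle n\rangle\xrightarrow{\ \int_\sY\ }C(\sX).
\]
\end{defn}

\begin{lem}\label{lem:Degree}
We have $\tr[y]=1$ for every $y\in Y(K)$, and $\int_\sY\gamma_f=1$ for every
$f$.
\end{lem}

\begin{proof}
The class $u_f=\int_\sY\gamma_f$ lies in
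$H^0(C(\sX))\subset H^0(\sX,\sO_\sX)$, so it is a function on $X$. After an
extension of scalars, a point $x$ of $X$ is a morphism $\Spf\sO\to\sX$. We apply
theorem~\ref{thm:Product}(1) to $x\times\id:\sY\to\sX\times\sY$, and find
\begin{equation}\label{eqn:Value}
u_f(x)=\tr[f(x)].
\end{equation}
First take $\sX=\sY$ and $f=\id$. By lemma~\ref{lem:Trace}, $u_{\id}=1$ on the
smooth locus of $\sY$, and hence everywhere. Now \eqref{eqn:Value} shows that
$\tr[y]=1$ for all points $y$, over every extension of scalars. For general $f$,
it then shows that $u_f=1$.
\end{proof}

\begin{thm}\label{thm:Main}
Let $\sO$ be a complete discrete valuation ring. Let $\sX$, $\sY$ and $\sT$ be
proper semistable models over $\sO$, and let $f:X\to Y$ and $g:Y\to T$ be
morphisms of their generic fibers. The following statements hold in $\DF(\sO)$.

(1) $(g\circ f)^\sharp=f^\sharp\circ g^\sharp$.

(2) If $f$ extends to a morphism $h:\sX\to\sY$, then $f^\sharp=h^*$.

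(3) $f^\sharp$ is a morphism of unital algebras.

(4) $f^\sharp$ commutes with extension of scalars, and $f^\sharp\otimes K$ is
the pull-back by $f$ on the de Rham cohomology of the generic fibers.
\end{thm}

\begin{proof}
On a product of several models, we use subscripts to indicate the factors from
which a class is pulled back. We write $a$ for a variable element. The
computations below use only the algebra structures and the K\"unneth
isomorphism, so they are identities of morphisms in $\DF(\sO)$.

\medskip\noindent
(1) In $X\times Y\times T$, the subvariety $\{y=f(x)\}$ is transverse both to
$\{z=g(y)\}$ and to $\{z=gf(x)\}$, and the two intersections are equal. By
theorem~\ref{thm:Product},
\[
(\gamma_f)_{12}\cdot(\gamma_g)_{23}=(\gamma_f)_{12}\cdot(\gamma_{gf})_{13}.
\]
Therefore
\begin{align*}
f^\sharp g^\sharp(a)
&=\int_\sY\int_\sT(\gamma_f)_{12}\cdot(\gamma_g)_{23}\cdot a_3\\
&=\int_\sY\int_\sT(\gamma_f)_{12}\cdot(\gamma_{gf})_{13}\cdot a_3
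=\Big(\int_\sY\gamma_f\Big)\cdot(gf)^\sharp(a),
\end{align*}
and we conclude by lemma~\ref{lem:Degree}.

\medskip\noindent
(2) The construction of $f^\sharp$ commutes with extension of scalars, since the
cycle classes and the trace do. So we may assume that we have
$\rho:\sB\to\sX\times\sY$ and $i:\sX'\to\sB$ as in lemma~\ref{lem:Graph}. By
corollary~\ref{cor:Toric}, $\rho^*\gamma_f$ is the class of the strict immersion
$i$. By lemma~\ref{lem:Gysin}, multiplication by this class factors through
$i^*$. Moreover $p_2\rho i=hp_1\rho i$, and $\rho^*$ is an isomorphism. Hence
\[
\gamma_f\cdot p_2^*a=\gamma_f\cdot p_1^*h^*a.
\]
Applying $\int_\sY$ and lemma~\ref{lem:Degree}, we get $f^\sharp a=h^*a$.

\medskip\noindent
(3) The unit is preserved by lemma~\ref{lem:Degree}. On
$\sX\times\sY\times\sY$, theorem~\ref{thm:Product} gives
\begin{equation}\label{eqn:Mult}
(\gamma_f)_{12}\cdot(\gamma_f)_{13}=(\gamma_f)_{12}\cdot(\gamma_{\id})_{23}.
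\end{equation}
Multiply by $a_2\cdot a'_3$ and integrate over the last two factors. The
left-hand side becomes $f^\sharp(a)\cdot f^\sharp(a')$. The right-hand side
becomes $f^\sharp(a\cdot\id^\sharp a')$, which is $f^\sharp(a\cdot a')$ by (2).

\medskip\noindent
(4) The first assertion was noted above. For the second, argue as in (2), using
the last assertion of lemma~\ref{lem:Gysin} for the graph of $f$.
\end{proof}

\subsection{Model independence}
Recall that $H^i(C(\sX))$ is the module $H^i_{\log\mathrm{dR}}(\sX/\sO)$ of the
introduction, and that $\Omega^\bullet_\sX\otimes k$ is the logarithmic de Rham
complex of the special fiber $\sX_k$. By formal GAGA, all our statements apply
equally to proper semistable $\sO$-schemes.

\begin{cor}\label{cor:Independence}
Let $\sX$ and $\sX'$ be two proper semistable models of the same rigid variety
$X$. There is a canonical isomorphism of algebras $C(\sX)\cong C(\sX')$ in
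$\DF(\sO)$ that induces the identity on the de Rham cohomology of $X$. These
isomorphisms satisfy the cocycle condition. In particular, the following depend
only on $X$:

(1) the modules $H^i_{\log\mathrm{dR}}(\sX/\sO)$ and $H^q(\sX,\Omega^p_\sX)$,
torsion included, and the lattices that they define in the cohomology of $X$;

(2) the Hodge to de Rham spectral sequence of $\sX$, and that of its reduction
modulo any power of $\pi$;

(3) the logarithmic Hodge numbers
$\dim_kH^q(\sX_k,\Omega^p_\sX\otimes k)$.
\end{cor}

\begin{proof}
Apply theorem~\ref{thm:Main} to $\id_X$, viewed as a morphism between the
generic fibers of $\sX$ and $\sX'$ in either direction. By parts (1) and (2) of
the theorem, the two resulting maps are inverse to each other. Each object in
the list is obtained from the filtered complex $C(\sX)$, from its derived
reduction modulo a power of $\pi$, or from the map $C(\sX)\to C(\sX)\otimes K$.
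\end{proof}

\begin{cor}
Let $X$ be a smooth proper rigid variety over $K$. Let $K'/K$ be a finite Galois
extension such that $X_{K'}$ has a proper semistable model $\sX'$ over $\sO'$.
Then the semilinear action of $\operatorname{Gal}(K'/K)$ on the de Rham
cohomology of $X_{K'}$ lifts canonically to a semilinear action on the object
$C(\sX')$ of $\DF(\sO')$. In particular, the inertia group acts linearly on the
logarithmic Hodge and de Rham cohomology of the special fiber, and these
representations do not depend on $\sX'$.
\end{cor}

\begin{proof}
For $\tau\in\operatorname{Gal}(K'/K)$, the conjugate $\tau^*\sX'$ is a second
semistable model of $X_{K'}$. Compose the semilinear isomorphism
$C(\sX')\to C(\tau^*\sX')$ with the isomorphism of
corollary~\ref{cor:Independence}. Our constructions commute with automorphisms
of $\sO'$. So the cocycle condition shows both that we get an action, and that
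it is independent of the model.
\end{proof}

\begin{cor}
Let $\sX$ and $\sY$ be proper semistable models of the same dimension. Let
$f:X\to Y$ be a morphism that is finite \'etale of degree $\delta$ over a dense
Zariski open subset of $Y$. Then there is a morphism
$f_\sharp:C(\sX)\to C(\sY)$ in $\DF(\sO)$ with
$f_\sharp\circ f^\sharp=\delta\cdot\id$. If $\delta$ is invertible in $\sO$,
then $C(\sY)$ is a direct summand of $C(\sX)$, and each logarithmic Hodge number
of $\sY_k$ is at most the corresponding one of $\sX_k$.
\end{cor}

\begin{proof}
Set $f_\sharp(a)=\int_\sX\gamma_f\cdot p_1^*a$. Multiply \eqref{eqn:Mult} by
$a_3$, and integrate over the first and third factors. This gives
\[
f_\sharp f^\sharp(a)=\Big(\int_\sX\gamma_f\Big)\cdot a.
\]
Let $y$ be a point over which $f$ is finite \'etale of degree $\delta$. By
theorem~\ref{thm:Product}(1), the value of the function $\int_\sX\gamma_f$ at
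$y$ is $\tr[f^{-1}(y)]$. After an extension of scalars, $f^{-1}(y)$ consists of
$\delta$ rational points, so this value is $\delta$ by lemma~\ref{lem:Degree}.
Such points $y$ are Zariski dense, and therefore $\int_\sX\gamma_f=\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AE} B.~Ang\'eniol and F.~El Zein, \emph{La classe fondamentale relative
d'un cycle}, Bull. Soc. Math. France M\'em. \textbf{58} (1978).

\bibitem{AHI} T.~Annala, M.~Hoyois and R.~Iwasa, \emph{Atiyah duality for
motivic spectra}, arXiv:2403.01561.

\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge
theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{Formal and rigid
geometry IV. The reduced fibre theorem}, Invent. Math. \textbf{119} (1995).

\bibitem{Cais} B.~Cais, \emph{Canonical integral structures on the de Rham
cohomology of curves}, Ann. Inst. Fourier \textbf{59} (2009).

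\bibitem{CK} K.~\v{C}esnavi\v{c}ius and T.~Koshikawa, \emph{The
$A_{\mathrm{inf}}$-cohomology in the semistable case}, Compos. Math.
\textbf{155} (2019).

\bibitem{CR} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of
the structure sheaf in positive characteristic}, Algebra Number Theory
\textbf{5} (2011).

\bibitem{ConradIrr} B.~Conrad, \emph{Irreducible components of rigid spaces},
Ann. Inst. Fourier \textbf{49} (1999).

\bibitem{Conrad} B.~Conrad, \emph{Grothendieck duality and base change}, Lecture
Notes in Math. \textbf{1750}, Springer, 2000.

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second edition,
Springer, 1998.

\bibitem{Godfrey} C.~Godfrey, \emph{Correspondences in log Hodge cohomology},
preprint, 2023.

\bibitem{Gros} M.~Gros, \emph{Classes de Chern et classes de cycles en
cohomologie de Hodge--Witt logarithmique}, M\'em. Soc. Math. France \textbf{21}
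(1985).

\bibitem{GNA} F.~Guill\'en and V.~Navarro Aznar, \emph{Un crit\`ere d'extension
des foncteurs d\'efinis sur les sch\'emas lisses}, Publ. Math. IH\'ES
\textbf{95} (2002).

\bibitem{Kato} K.~Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116}
(1994).

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat,
\emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer,
1973.

\bibitem{Kleiman} S.~Kleiman, \emph{On the vanishing of $H^n(X,\mathcal F)$ for
an $n$-dimensional variety}, Proc. Amer. Math. Soc. \textbf{18} (1967).

\bibitem{KW} E.~Kunz and R.~Waldi, \emph{Regular differential forms}, Contemp.
Math. \textbf{79}, Amer. Math. Soc., 1988.

\end{thebibliography}
\end{document}
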